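\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}\newcommand{\jx}{\langle x\rangle}
\newcommand{\uD}{\underline D}\newcommand{\uA}{\underline A}\newcommand{\uB}{\underline B}
\newcommand{\bu}{\mathbf u}\newcommand{\bbf}{\mathbf f}\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}\newcommand{\br}{\mathbf r}\newcommand{\bV}{\mathbf V}
\newcommand{\bJ}{\mathbf J}\newcommand{\bM}{\mathbf M}\newcommand{\bN}{\mathbf N}
\newcommand{\bF}{\mathbf F}\newcommand{\bC}{\mathbf C}
\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
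\newcommand{\cQ}{\mathcal Q}\newcommand{\cC}{\mathcal C}\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\newcommand{\sd}{\mathsf d}\newcommand{\cc}{\mathsf c}
\newcommand{\Ol}{O_{\rm loc}}\newcommand{\Od}{O_{\rm dec}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp decay near the self-dual vortex without symmetry]{The sharp rate of relaxation to the degree-one self-dual vortex without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of small localized perturbations of the degree-one vortex in the self-dual abelian Yang--Mills--Higgs model on $\R^{1+2}$, with no symmetry assumption. The solution scatters to a moving vortex. The perturbation is $O(\sqrt{\log t/t})$ in $L^\infty$, and this rate is optimal. Hence the decay estimates that L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani proved for equivariant perturbations are false in general.

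The logarithm comes from a $p$-wave resonance at the edge of the continuous spectrum. Its amplitude decays only like $1/\log t$ under the linearized flow. We show that the nonlinearity damps it through a new Fermi Golden Rule, which we verify by hand, and that $t/\log t$ times its squared amplitude converges to one of at most three universal values. In the equivariant class we obtain the damping law of the internal mode with the exact constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The self-dual model}
Let $\phi:\R^{1+2}\to\C$, $D_\mu=\partial_\mu-iA_\mu$ and $F=dA$. In the signature $(-,+,+)$ the equations are
\begin{equation}\label{eq:model}
D^\mu D_\mu\phi+\tfrac12(1-|\phi|^2)\phi=0,\qquad \partial^\mu F_{\mu\nu}+\Im(\bar\phi D_\nu\phi)=0 .
\end{equation}
We identify planar vectors with complex numbers and put $D_\pm=D_1\pm iD_2$, $\partial_\pm=\partial_1\pm i\partial_2$, $B=F_{12}$ and
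\[
\Pi=D_0\phi,\qquad E=F_{01}+iF_{02},\qquad \Psi=D_+\phi,\qquad G=B-\tfrac12(1-|\phi|^2).
\]
For fields of degree one, Bogomolny's identity gives the conserved energy as
\begin{equation}\label{eq:energy}
\mathcal E=\pi+\frac12\int_{\R^2}\big(|\Pi|^2+|E|^2+|\Psi|^2+G^2\big)\,dx .
\end{equation}
Up to translations and gauge transformations, the only minimizer \cite{JT} is the vortex $\Phi=U(r)e^{i\theta}$, $\uA=a_\theta(r)\,d\theta$, where
\[
U'=(1-a_\theta)U/r,\qquad a_\theta'=r\uB,\qquad \uB=\tfrac12(1-U^2).
\]
Both profiles increase from $0$ to $1$ and converge exponentially. Underlined symbols refer to the vortex. We measure the data by the gauge-covariant quantity
\[
X=(D_\mu\phi,\ F_{\mu\nu},\ 1-|\phi|^2).
\]
Regular data generate global solutions, and their Sobolev norms are locally bounded in time \cite{BM}.

\subsection{Spectral decomposition}
A perturbation of $(\Phi,\uA)$ is a function $u=(\varphi,\eta):\R^2\to\C^2$. We write $(f,g)=\int f\cdot\bar g$ and $\langle f,g\rangle=\Re(f,g)$, and set
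\begin{gather*}
\cB u=(\uD_+\varphi-i\Phi\eta,\ -i\partial_-\eta+\bar\Phi\varphi),\qquad
\cB^*(f,g)=(-\uD_-f+\Phi g,\ i\bar\Phi f-i\partial_+g),\\
\cG\chi=\cB^*(0,i\chi)=(i\chi\Phi,\partial_+\chi),\qquad \cG^*u=\Im(\bar\Phi\varphi)-\operatorname{div}\eta .
\end{gather*}
In Stuart's gauge $\cG^*u=0$, the linearized equation for $\bu=(u,\partial_tu)$ is $\partial_t\bu=\bJ\bu$, where $\bJ=\left(\begin{smallmatrix}0&1\\-\bM&0\end{smallmatrix}\right)$ and $\bM=\cB^*\cB$. The continuous spectrum of $\bM$ is $[1,\infty)$.

Let $\psi$ be the normalized ground state of $-\Delta+U^2$, with eigenvalue $\lambda^2\approx0.777$, and let $w=U/r$. The functions
\[
\Theta=(\tfrac12\uD_-\Phi,\ i\uB),\qquad Y=\lambda^{-1}\cB^*(0,\psi),\qquad W=\cB^*(w,0)
\]
satisfy $\bM\Theta=0$, $\bM Y=\lambda^2Y$ and $\bM W=W$. The first generates translations, and $\|\Theta\|_2^2=\pi$. The second is the internal mode. The third satisfies $|W|\simeq r^{-1}$ at infinity, so it is a threshold resonance and not an eigenfunction.

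Rotations act by $u\mapsto e^{-i\vartheta}u(e^{i\vartheta}x)$. They fix $Y$, and they multiply $\Theta$ by $e^{-i\vartheta}$ and $W$ by $e^{-2i\vartheta}$. A field is \emph{equivariant} if all rotations fix it. We call it \emph{even} if the rotation by $\pi$ fixes it, and \emph{odd} if that rotation changes its sign. Thus $Y$ and $W$ are even and $\Theta$ is odd.

For $z=(z_0,z_+,z_-)\in\C^3$ let $\omega_0=\lambda$ and $\omega_\pm=1$. Let $\sd_j$ be the derivative with respect to $\arg z_j$, and put $\sd=\sum_j\omega_j\sd_j$. Define
\[
u^{(1)}(z)=(z_0+\bar z_0)Y+(z_++\bar z_-)W,\qquad \bu^{(1)}(z)=(u^{(1)},\sd u^{(1)}),
\]
\[
\ell_0(f)=\tfrac12\langle f_1,Y\rangle+\tfrac1{2i\lambda}\langle f_2,Y\rangle,\qquad
\ell_+(f)=\tfrac12(f_1-if_2,W),\qquad \ell_-(f)=\tfrac12\overline{(f_1+if_2,W)} .
\]
Then $\sd\bu^{(1)}=\bJ\bu^{(1)}$ and $\ell_j(\bJ f)=i\omega_j\ell_j(f)$.

Finally, let $\bJ_0$ be $\bJ$ with $1-\Delta$ in place of $\bM$, and let $S(t)=e^{t\bJ_0}$. The map $\Lambda(\varphi,\eta)=\chi_1(r)(e^{-i\theta}\varphi,\eta)$ removes the phase at infinity. Here $\chi_1$ is smooth, vanishes near $0$, and equals $1$ for $r\ge1$. The differential operators $\cV=\Lambda\bJ-\bJ_0\Lambda$ and $\cV'=\bJ\Lambda^*-\Lambda^*\bJ_0$ have exponentially decaying coefficients.

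\subsection{Main result}
We decompose a solution around a center $\xi(t)$ as
\begin{equation}\label{eq:dec}
(\phi,A_1+iA_2)(t,\cdot+\xi(t))=(\Phi,\uA)+u,\qquad (\Pi,E)(t,\cdot+\xi(t))=p=q-b\Theta,
\end{equation}
where $b(t)\in\C$, $\cG^*u=0$ and $(u,\Theta)=(q,\Theta)=0$. We put $\bu=(u,q)$.

\begin{theorem}\label{thm:main}
There are absolute constants $\Gamma,L_1,L_2>0$ with the following property. Given $\delta>0$ there is $N$, and given $K\ge1$ there is $\eps_0>0$, such that the following holds for $0<\eps\le\eps_0$. Let $(\phi,A)$ be a solution of \eqref{eq:model} of degree one with
\begin{equation}\label{eq:hyp}
\mathcal E\le\pi+\eps^2,\qquad \|\jx X(0)\|_{L^2}+\sum_{k\le N}\|D_x^kX(0)\|_{L^2}\le K .
\end{equation}
After a Lorentz boost of speed $O(\eps)$ and a gauge transformation, \eqref{eq:dec} holds for all $t\ge0$, with $\|\bu\|_{H^1\times L^2}\lesssim\eps$. Moreover, there are amplitudes $z_0=\ell_0(\bu)$ and $z_\pm$ with the following properties.
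\begin{itemize}
\item[(i)] There is $\bu_+\in H^1\times L^2$ such that for $t\ge2$,
\begin{gather*}
\|\bu-\bu^{(1)}(z)\|_{L^\infty}+|\dot\xi|+|b|\lesssim t^{-1+\delta},\\
\big\|\bu(t)-\Lambda^*\big[(S(t)\bu_+)(\cdot+\xi(t))\big]\big\|_{H^1\times L^2}\lesssim t^{-\frac12+\delta}.
\end{gather*}
\item[(ii)] For $t\ge2$ we have $|z_0|^2\lesssim\eps^2/(1+\eps^2t)$ and $|z_\pm|^2\lesssim\log t/t$. The limit
\[
L=\lim_{t\to\infty}\frac t{\log t}\big(|z_+|^2+|z_-|^2\big)
\]
exists and belongs to $\{0,L_1,L_2\}$. If $L=0$, then $|z_\pm|^2\lesssim1/t$.
\item[(iii)] If the solution is even, no boost is needed and $\xi\equiv0$. If in addition $|\ell_+(\bu(0))|+|\ell_-(\bu(0))|\ge\eps/K$, then $L>0$.
\item[(iv)] If the solution is equivariant, then $z_\pm\equiv0$. If in addition $|z_0(0)|\ge\eps/K$, then uniformly for $t\ge0$,
\[
|z_0(t)|^2=\big(1+O(\eps^{1/5})\big)\frac{|z_0(0)|^2}{1+\Gamma|z_0(0)|^2t}.
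\]
\end{itemize}
The implicit constants depend only on $\delta$ and $K$.
\end{theorem}

\begin{remark}
By (i) and (ii), $\|\bu(t)\|_\infty\lesssim\sqrt{\log t/t}$, and the reverse inequality holds for large $t$ when $L>0$. This case occurs for arbitrarily small compactly supported perturbations. Take $\Pi=E=0$ and $u(0)=s\,\cB^*(f,0)$, with $s>0$ small and $0\le f\in C_c^\infty$ radial and nonzero. Then $\ell_\pm(\bu(0))=\frac s2\int fw>0$, so (iii) applies.
\end{remark}

\begin{remark}
Theorem 1.1 of \cite{LPPSS3} assumes that the perturbation is equivariant and small in $\jx^{-1}(H^2\times H^1)\cap(H^N\times H^{N-1})$. Such data satisfy \eqref{eq:hyp}. That theorem gives the rate $t^{-1+\delta}$ for the projection onto the continuous spectrum. It bounds the energy of the internal mode above and below by multiples of $\eps^2/(1+\Gamma_j\eps^2t)$, with two different constants $\Gamma_j$.

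Part (iv) replaces these bounds by one asymptotic law. (The second internal mode of \cite{LPPSS3} is $iY=\lambda^{-1}\cG\psi$, and its amplitude vanishes in Stuart's gauge.) Part (iii) shows that without equivariance the projection onto the continuous spectrum can decay as slowly as $\sqrt{\log t/t}$, more slowly than the internal mode.
\end{remark}

\begin{remark}
Several questions remain open. We do not remove the weight or the regularity in \eqref{eq:hyp}, nor the loss $t^\delta$ in (i). We do not decide which of $L_1,L_2$ is attained, and the criterion (iii) is proved only for even solutions. We also do not track the dependence on $\eps$ in (i), which \cite{LPPSS3} does for $t\le\eps^{-2}$.
\end{remark}

\subsection{References}
The closest work is the series \cite{LPPSS1,LPPSS2,LPPSS3}. We use two computer-assisted facts from \cite{LPPSS1}, stated in Section~\ref{sec:spec}. We also borrow from these papers the use of the supersymmetric partner $\cB\cB^*$, and the idea of doing the normal form analysis for the flat equation. The gauge and the modulation argument are due to Stuart \cite{Stu}; for orbital stability see \cite{Gus}. Normal modes of vortices and their radiation are studied numerically in \cite{GH,AI1,AI2}.

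Radiation damping of eigenfunctions goes back to \cite{Sig,BP,SW}. See \cite{LP} for a quadratic equation in three dimensions and \cite{Fan} for a cubic one in two. That the sign of the damping follows from variational structure is a principle we take from \cite{BC}. The function $w$ is an Aharonov--Casher state \cite{AC}. The linear theory of planar threshold resonances is developed in \cite{JN,EG,Kov,CDMY}. The new point here is the nonlinear damping of such a resonance, and its exact law.

We also use Shatah's normal form \cite{Sha}, covariant energy estimates in the spirit of \cite{Mon}, and a topological choice of parameters as in \cite{CMM}.

\subsection{Organization of the paper}
Section~\ref{sec:over} outlines the proof. Section~\ref{sec:setup} sets up the bootstrap and Section~\ref{sec:lin} contains the linear theory. Section~\ref{sec:rad} treats the radiation, Sections~\ref{sec:fgr} and~\ref{sec:ode} treat the amplitudes, and Section~\ref{sec:end} concludes.

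\subsection{Notation and conventions}
We take $\delta$ small and $\sigma=\delta^2$. Constants in exponents such as $t^{O(\delta)}$ are absolute, and $\delta$ is renamed at the end. In estimates, powers and logarithms of a time $t\ge0$ mean those of $2+t$. We write $f=O_2(t^{-a})$ if $\|f\|_{L^2(T,2T+1)}\lesssim T^{1/2-a}$ for all $T\geq0$, the norm being taken within the time interval under consideration. The letter $\chi$ denotes a radial cutoff to the unit disc.

The proof has finitely many steps, each costing an absolute number of derivatives and weights. We fix absolute numbers $1\ll n_0\ll n\ll k_0$ and take $N\gg k_0/\sigma$. From Section~\ref{sec:nf} on, every spatial estimate includes derivatives up to an order $k\le k_0$, which may drop from one statement to the next. We write $f=\Ol(\rho)$ if $|f|\lesssim\rho\jx^{n_0}$, and $f=\Od(\rho)$ if $|f|\lesssim\rho\jx^{-n/2}$. Put
\[
f^*(x)=\sup_y\,\langle x-y\rangle^{-n}\sum_{j\le k}|\nabla^jf(y)| .
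\]
A multilinear operator is \emph{quasi-local} if its output is bounded pointwise by the product of the functions $f^*$ of its arguments. It is \emph{localized} if it gains a further factor $\jx^{-n}$.

\section{Overview of the Proof}\label{sec:over}

Under the linearized flow the amplitude of $W$ is asymptotic to $c_*\ell_\pm/\log t$ for some $c_*>0$, and $\ell_\pm$ is conserved up to a phase. Everything else, apart from the eigenfunctions, decays like $t^{-1+}$. We show that the relation
\[
z_\pm\approx c_*\,\ell_\pm(\bu)/\log t
\]
survives in the nonlinear problem, with an error $O(t^{-1/2})$. After a normal form, $\ell_\pm(\bu)$ obeys a cubic ODE. The second harmonic of the resonance lies in the continuous spectrum, so this ODE is dissipative. Schematically,
\[
\log t\;\tfrac d{dt}|z_\pm|^2\approx-|z_\pm|^4,\qquad\text{whence}\qquad|z_\pm|^2\approx\log t/t .
\]
The error $O(t^{-1/2})$ is smaller than this only by $\sqrt{\log t}$, so a few estimates must be free of losses.

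The bootstrap itself allows a loss $t^\delta$. A first pass through the estimates for the radiation turns it into lossless $L^3$ and $L^6$ bounds, and into the ODE with errors that gain a power of $t$. The ODE then gives the sharp bound on $z$, and a second pass closes the bootstrap. Conservation of momentum controls the velocity of the vortex. The Lorentz frame in which this velocity tends to zero is found by Brouwer's theorem.

\section{Setting up the Analysis}\label{sec:setup}

\subsection{Covariant estimates and Lorentz boosts}
Differentiating \eqref{eq:model} gives
\begin{align*}
(D^\mu D_\mu-1)D_\nu\phi&=-\tfrac32(1-|\phi|^2)D_\nu\phi-2iF^\mu{}_\nu D_\mu\phi,\\
(\Box-1)F_{\mu\nu}&=-(1-|\phi|^2)F_{\mu\nu}-2\Im(\overline{D_\mu\phi}D_\nu\phi),\\
(\Box-1)(1-|\phi|^2)&=-(1-|\phi|^2)^2-2\overline{D^\mu\phi}D_\mu\phi .
\end{align*}
Also, $D_0X$ is linear in $D_xX$ and in products of $\phi$ with $X$. Hence $R_k=(D^\mu D_\mu-1)D_x^kX$ is a sum of products of $m\ge2$ factors $D_x^{j_i}X$, with $\sum j_i+m-2\le k$ and with coefficients polynomial in $\phi,\bar\phi$.

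Let $\|X\|_{k,\Omega}=\sum_{j\le k}\|D_x^jX\|_{L^2(\Omega)}$, where $\Omega$ is the plane, or a disc of radius at least $1$, or the exterior of such a disc. The Gagliardo--Nirenberg inequalities hold for covariant derivatives with constants independent of $A$. Indeed, they follow from Kato's inequality and from inequalities on segments, where $A$ can be gauged away. As long as $\phi$ and $\|X\|_{0,\Omega}$ are bounded, they give
\begin{equation}\label{eq:moser}
\|R_k\|_{L^2(\Omega)}\lesssim\|X\|_{0,\Omega}\|X\|_{k+1,\Omega},\qquad
\|R_k\|_{L^2(\Omega)}\lesssim\|X\|_{L^\infty(\Omega)}\|X\|_{k,\Omega},
\end{equation}
the second when $\|X\|_{L^\infty(\Omega)}\lesssim1$.

\begin{lemma}\label{lem:boost}
Assume \eqref{eq:hyp}, and boost the solution by a velocity $\mathrm v=O(\eps)$. The new solution has degree one. It satisfies \eqref{eq:hyp} with $(\eps,K,N)$ replaced by $(C\eps,C(K),\lfloor N/3\rfloor)$. Its momentum is $-\pi\mathrm v+\mathcal P+O(\eps^2)$, where $\mathcal P=O(\eps)$ is the original momentum.
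\end{lemma}

\begin{proof}
In $\Omega_t=\{|x|\ge R+|t|\}$ the energy inequality gives $\|X\|_{0,\Omega_t}\lesssim1/R$. By the first bound in \eqref{eq:moser}, Gronwall's lemma and a continuity argument for $\|\phi\|_\infty$, the norm $\|X\|_{N,\Omega_t}$ stays bounded for $|t|\le cR$. The same holds on $\R^2$ for $|t|\le c$. So all covariant space-time derivatives of $X$ of order at most $N-2$ are bounded in the region $|t|\le c'\jx$, which contains the tilted initial slice.

The energy in the part $|x|\ge2R$ of that slice is bounded by a multiple of the initial energy in $|x|\ge R$. Integrating against $R\,dR$ gives the weighted bound. On an annulus $|x|\sim R$ of the slice, the $L^2$ norms of order $0$ and $N-2$ are $O(R^{-1})$ and $O(R)$. Interpolation and summation give the bounds of order at most $N/3$. The degree is unchanged because $|\phi|\ge\frac12$ far out in the region. Finally, energy and momentum form a Lorentz vector, and $|\mathcal P|\lesssim\|(\Pi,E)\|_2\lesssim\eps$.
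\end{proof}

We keep the letters $\eps,K,N$ for the new values.

\subsection{Modulation and evolution equations}
\begin{lemma}\label{lem:mod}
The decomposition \eqref{eq:dec} exists for all $t$, with $\xi\in C^1$, $|\xi(0)|\lesssim1$ and $\|u\|_{H^1}+\|p\|_2\lesssim\eps$. The function $\bu$ is continuous in $H^N$, and $\|\bu(0)\|_{H^N}\lesssim1$. The number $b(t)$ is continuous in $(\mathrm v,t)$.
\end{lemma}

\begin{proof}
Consider a sequence of data satisfying \eqref{eq:hyp} with $\eps\to0$. Outside a fixed disc we have $|\phi|\ge\frac12$, and there we choose the gauge $\phi=|\phi|e^{i\theta}$. We patch this to a Coulomb gauge inside. The differences from $(\Phi,\uA)$ are then bounded in $H^2\cap\jx^{-1}L^2$, hence precompact in $H^1$. Any limit minimizes \eqref{eq:energy}. So for small $\eps$ the data are $H^1$-close to a bounded translate of the vortex, modulo gauge.

The derivative of $(\cG^*u,(u,\Theta))$ with respect to the gauge function and to the covariant translation is $\operatorname{diag}(-\Delta+U^2,\pi)$, which is invertible. As in \cite{Stu}, the implicit function theorem gives a unique small solution, which is $C^1$ in $t$. In this gauge
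\begin{equation}\label{eq:PsiG}
(\Psi,G)=\cB u+(-i\eta\varphi,\ \tfrac12|\varphi|^2).
\end{equation}
Since $\|\cB u\|_2\gtrsim\|u\|_{H^1}$ on $\Theta^\perp$ (Section~\ref{sec:spec}), conservation of \eqref{eq:energy} gives the bound, and the decomposition continues for all time. Elliptic regularity in \eqref{eq:PsiG} gives the $H^N$ statements. The slices depend continuously on $(\mathrm v,t)$ on compact sets and have uniformly small tails on bounded time intervals. This gives the last claim.
\end{proof}

Let $v=\dot\xi$, $\cD=\partial_t-v\cdot\uD$ and $A_0(t,\cdot+\xi)=\eta_0-v\cdot\uA$. Here $\uD$ acts on $\eta$ as $\nabla$. The equations \eqref{eq:model} consist of Gauss' law and of $D_0\Pi=D_-\Psi-G\phi$, $\partial_tE=i\partial_+G-i\bar\phi\Psi$. They become
\begin{gather}
\cD u=p+v\Theta+\cG\eta_0+(i\eta_0\varphi,0),\qquad \cD p=-\bM u+\cN(u)+(i\eta_0\Pi,0),\label{eq:sys}\\
\cN(u)=\cB^*(i\eta\varphi,-\tfrac12|\varphi|^2)-(i\bar\eta\Psi+G\varphi,\ i\bar\varphi\Psi).\label{eq:N}
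\end{gather}
In \eqref{eq:N} we read $G$ as $\Re(\cB u)_2+\frac12|\varphi|^2$. Then $\cN=\cN_2+\cN_3$ is minus the gradient of the cubic and quartic part of the static energy.

Gauss' law reads $\cG^*p=-\Im(\bar\varphi\Pi)$. Let $P$ be the orthogonal projection onto $\Theta^\perp$. Applying $\cG^*$ and $1-P$ to the first equation in \eqref{eq:sys} gives
\begin{equation}\label{eq:ell}
\begin{gathered}
\big(-\Delta+U^2+\Re(\bar\Phi\varphi)\big)\eta_0=\Im(\bar\varphi\Pi)+\Im(\overline{v\cdot\uD\Phi}\,\varphi),\\
(b-v)\Theta=(1-P)\big(v\cdot\uD u+(i\eta_0\varphi,0)\big).
\end{gathered}
\end{equation}
The terms $-i\eta_j\phi$ and $-\nabla\eta_j$ in the momentum density cancel by Gauss' law. So the conserved momentum is exactly
\begin{equation}\label{eq:mom}
\mathcal P_j=\pi b_j-\langle p,\uD_ju\rangle .
\end{equation}

\subsection{Bootstrap setup}
On an interval $[0,T_*]$ we assume
\begin{align}
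|b|&\le2t^{-1+\delta},\label{eq:B1}\\
|\bu|+|\nabla u|&\le t^{\delta}\big(t^{-\frac12}\jx^{-1}+t^{-1}\big).\label{eq:B2}
\end{align}
All constants are independent of $T_*$. By interpolation, $\|u\|_\infty\lesssim\eps^{1/2}$. Then \eqref{eq:ell} gives
\begin{equation}\label{eq:v}
|v-b|\lesssim t^{-\frac32+O(\delta)},\qquad|\xi(t)-\xi(s)|\lesssim t^{-1+\delta}(t-s)\quad(s\le t).
\end{equation}

\begin{lemma}\label{lem:high}
We have $\|\jx\bu(0)\|_2+\|\jx^{1-\sigma}\bu^*(0)\|_2\lesssim1$, and on $[0,T_*]$
\begin{equation}\label{eq:crude}
\begin{gathered}
\bu^*\lesssim t^{O(\delta)}\big(t^{-\frac12}\jx^{-1}+t^{-1}\big),\qquad\|\bu^*\|_{L^2\cap L^\infty}\lesssim\eps^{1-\sigma}t^{O(\delta)},\\
\|\jx^{1-\sigma}\bu^*\|_{L^2(|x|\ge4t)}\lesssim t^{O(\delta)} .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
In the original coordinates, and for $T\le T_*$, let
\[
\mathcal Y_k=\sup_{t\le T}\|X\|_{k,\R^2}+\sum_{j\le k}\|\jx^{-1/2}D_x^jX\|_{L^2([0,T]\times\R^2)} .
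\]
Then $\mathcal Y_0\lesssim T^{1/2}$. We apply to $f=D_x^kX$ the energy multiplier $D_0f$ and the Morawetz multipliers $m\cdot D_xf+\frac12(\operatorname{div}m)f$, where $m=x/\sqrt{R^2+|x|^2}$ and $1\le R\le T$ is dyadic. The latter control $R^{-1}\iint_{|x|\le R}|D_xf|^2$. The errors are the energy, $\iint\jx^{-3}|f|^2$, and $\iint(|R_k|+|F||f|)(|Df|+|f|)$.

By \eqref{eq:B2} and \eqref{eq:v}, $|X|\lesssim T^\delta\jx^{-1}+t^{-1+\delta}$. The second bound in \eqref{eq:moser}, applied on unit discs, therefore gives
\[
\mathcal Y_{k+1}^2\lesssim\log T\,\big(1+\mathcal Y_k^2+T^\delta\mathcal Y_k\mathcal Y_{k+1}\big).
\]
Hence $\mathcal Y_N\lesssim T^{1/2+2N\delta}$. By \eqref{eq:PsiG}, Moser's inequality and induction on the order, $\|\bu\|_{H^N}$ obeys the same bound. Interpolating this bound with exponent $O(k_0/N)\le\sigma$ costs a factor $t^{O(\delta)}$. We interpolate it with \eqref{eq:B2} on unit discs, and with $\|\bu\|_2\lesssim\eps$. This gives the first line of \eqref{eq:crude}.

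Let $\mathsf m=1+(|x|-2t)_+$. The weighted energy inequality gives $\|\mathsf mX(t,\cdot+\xi)\|_2\lesssim1$. We have $u=\cB^*(\cB\cB^*)^{-1}\cB u$, and this inverse has an exponentially decaying kernel. So \eqref{eq:PsiG} and the smallness of $\|u\|_\infty$ give $\|\mathsf m\bu\|_2\lesssim1$. Interpolation on dyadic annuli gives the remaining claims.
\end{proof}

\subsection{The normal form}\label{sec:nf}
Let $\bN_2,\bN_3$ be the quadratic and cubic Taylor terms in $\bu$ of
\[
\big(\cG\eta_0+(i\eta_0\varphi,0),\ \cN(u)+(i\eta_0\Pi,0)\big),
\]
where $\eta_0$ is given by \eqref{eq:ell} with $v=b=0$. They are quasi-local. We identify homogeneous polynomials with their symmetric real multilinear forms.

We have $\bN_2(f,g)=\Lambda^*\bN_2^0(\Lambda f,\Lambda g)$ up to a localized operator, where $\bN_2^0$ is the corresponding form at the vacuum. This form commutes with translations and rotations. Its symbol is smooth, with polynomially bounded derivatives. Since
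\[
|\langle k_1+k_2\rangle\pm\langle k_1\rangle\pm\langle k_2\rangle|\gtrsim(\langle k_1\rangle+\langle k_2\rangle)^{-1},
\]
there is a form $\cT^0$ with the same properties and with $2\cT^0(\bJ_0f,f)-\bJ_0\cT^0(f,f)=\bN_2^0(f,f)$; see \cite{Sha}. Such symbols define quasi-local operators, by integration by parts in their kernels. Put $\cT(f,g)=\Lambda^*\cT^0(\Lambda f,\Lambda g)$ and $\bbf=\bu-\cT(\bu,\bu)$. Projecting \eqref{eq:sys} by $P$ and using \eqref{eq:ell}, \eqref{eq:v} and \eqref{eq:crude}, we obtain
\begin{equation}\label{eq:f}
(\cD-\bJ)\bbf=\cQ(\bu)+\cC(\bu)+\cL(v,\bu)+\cR,\qquad|\cR|\lesssim(\bu^*)^4+t^{-2+O(\delta)}\jx^{-n},
\end{equation}
where
\[
\cQ(f)=P\bN_2(f)-2\cT(\bJ f,f)+\bJ\cT(f,f),\qquad\cC(f)=P\bN_3(f)-2\cT(f,P\bN_2(f)).
\]
The form $\cQ$ is localized. The term $\cL$ is localized and bilinear, and $\cL(v,\cdot)$ exchanges even and odd functions.

A monomial $z^\alpha$ in $z,\bar z$ has the frequency $\omega_\alpha$ given by $\sd z^\alpha=i\omega_\alpha z^\alpha$. The frequencies of the quadratic monomials form the set
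\[
\Omega=\{0,\ \pm2,\ \pm2\lambda,\ \pm1\pm\lambda\},
\]
which contains neither $\pm1$ nor $\pm\lambda$. Write $\bN_2(\bu^{(1)})=\sum z^\alpha\bN_\alpha$, and define $\cQ_\alpha$ and $\cT_\alpha$ in the same way. These functions are even, hence orthogonal to $\Theta$. Moreover $\bN_\alpha,\cT_\alpha=O(\jx^{-2})$ and $\cQ_\alpha=\bN_\alpha-(i\omega_\alpha-\bJ)\cT_\alpha$. We define the outgoing second-order profile by
\begin{equation}\label{eq:u2}
\bu^{(2)}(z)=\sum_\alpha z^\alpha(i\omega_\alpha+0-\bJ)^{-1}\bN_\alpha=\sum_\alpha z^\alpha\big((i\omega_\alpha+0-\bJ)^{-1}\cQ_\alpha+\cT_\alpha\big).
\end{equation}
By the limiting absorption principle stated below, it lies in $\jx^{1/2+\sigma}H^k$.

\section{Linear Theory}\label{sec:lin}

\subsection{Spectral theory}\label{sec:spec}
We use the following results from \cite[Theorem 1.1, the remark after it, and Proposition 4.3]{LPPSS1}.
\begin{itemize}
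\item[(S1)] On radial functions, $-\Delta+U^2$ has exactly one eigenvalue below $1$, namely $\lambda^2\in(0.777,0.778)$. The equation $(-\Delta+U^2-1)f=0$ has no bounded radial solution $f\ne0$.
\item[(S2)] $\langle\delta(\bM-4\lambda^2)\cN_2(Y),\cN_2(Y)\rangle>0$. This is the inequality $D_1<0$ of \cite{LPPSS3}.
\end{itemize}
We also use the limiting absorption principle \cite{JMP,Rob}. Let $H=-(\nabla-iA)^2+V$, where $|\nabla^j(A,V)|\lesssim\jx^{-1-j}$ for all $j$, and suppose that $H$ has no positive eigenvalues. Then for $s>j+\frac12$, the operator $\jx^{-s}(H-\zeta\pm i0)^{-1}\jx^{-s}$ is $C^j$ in $\zeta>0$, and its derivatives are bounded as $\zeta\to\infty$.

A direct computation gives $\cB\cB^*=1+\operatorname{diag}(H_1,H_3)$, where
\[
H_1=-\uD_-\uD_+,\qquad H_2=-\uD_+\uD_-=-\uD^2+\uB,\qquad H_3=-\Delta+U^2-1 .
\]
The operator $H_2$ is the partner of $H_1$. In each angular sector the eigenvalue equations are exponentially small perturbations of Bessel's equation at infinity, so there are no positive eigenvalues. The kernel of $\uD_+$ consists of the products of $w$ with entire functions, so $H_1\ge0$ has no kernel in $L^2$.

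\emph{Neither $H_2$ nor $H_3$ has a bounded null solution other than zero.} If $H_2f=0$, then $\Delta|f|^2\ge2\uB|f|^2$, and bounded subharmonic functions on the plane are constant. For $H_3$, the radial sector is covered by (S1). In a sector $m\ne0$, a bounded solution of $H_3f=\zeta f$ with $\zeta\le0$ satisfies
\[
|f(r)|\le\frac1{2|m|}\int_0^\infty\min\Big(\frac rs,\frac sr\Big)^{|m|}(1-U^2)|f|\,s\,ds .
\]
It tends to zero at both ends, and $\int(1-U^2)s\,ds=2$. Evaluating at a maximum of $|f|$ gives $f=0$.

It is classical that $\ker\cB=\C\Theta$ \cite{Stu}. So the eigenspaces of $\bM$ are $\C\Theta$ and $\C Y$. Let $P_c$ be the projection onto their orthogonal complement.

\begin{lemma}\label{lem:thr}
Let $H$ be $H_2$ or $H_3$. As an operator from $\jx^{-n_0}L^2$ to $\jx^{n_0}L^2$, its spectral density satisfies
\[
\delta(H-\zeta)=\frac{c\;e\otimes\bar e}{(\log\zeta+d)^2+\pi^2}+O(\zeta^{1-\sigma})\qquad(\zeta\downarrow0),
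\]
where $c>0$, $d\in\R$ and $He=0$. The error is stable under $(\zeta\partial_\zeta)^j$ for $j\le2$. For $H_2$ we may take $\uD_-e=w$.
\end{lemma}

\begin{proof}
We follow the scheme of \cite{JN}. In the case of $H_2$, conjugate by the unitary $e^{i\theta}$. Then $\mathcal W=(H+1)^{-1}-(1-\Delta)^{-1}$ remains compact after multiplication on both sides by any power of $\jx$. This holds because the two operators agree up to exponentially decaying terms for $r\ge1$, and both resolvents have exponentially decaying kernels.

With $\mu=(1+\zeta)^{-1}$ we have
\[
((H+1)^{-1}-\mu)^{-1}=-(1+\zeta)-(1+\zeta)^2(H-\zeta)^{-1}.
\]
The corresponding free operator equals $l\,1\otimes1+r_1(\zeta)$. Here $l=\frac1{4\pi}\log(-\zeta)$, and $r_1(\zeta)=r_1(0)+O(|\zeta|^{1-\sigma})$ with symbol bounds up to the real axis, by the expansion of the Hankel function. The solution of $((H+1)^{-1}-\mu)g=h$ is $g=r_1f+\gamma$, where the function $f$ and the scalar $\gamma$ solve
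\[
f+\mathcal W(r_1f+\gamma)=h,\qquad\textstyle\int f-\gamma/l=0 .
\]

For $\zeta=0$ and $1/l=0$ this system is Fredholm of index zero. An element of its kernel has $\int f=0$, so $g$ is a bounded solution of $Hg=0$. Thus $g=0$, and then $f=0$ and $\gamma=0$. So the system is invertible. The term $\gamma/l$ is a rank-one perturbation, and therefore
\[
(H-\zeta)^{-1}=R'+\frac{e\otimes e'}{\log(-\zeta)+d}+O(|\zeta|^{1-\sigma})
\]
with a fixed operator $R'$. The function $e$ is the solution with $h=0$ and $\int f=1$, so it grows logarithmically. The functional $e'$ is a nonzero multiple of $h\mapsto\gamma$, which does not vanish at $h=\mathcal W1$. Self-adjointness for $\zeta<0$ and positivity of the spectral density give the stated form.

For $H_2$, the function $e^{i\theta}U^{-1}\int_0^rU^2\,ds/s$ is a null solution of logarithmic growth, and $\uD_-$ maps it to $w$. It is a multiple of $e$, since there is no bounded null solution.
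\end{proof}

\subsection{The linearized evolution}
With $d$ as in Lemma~\ref{lem:thr} for $H_2$, and with $\zeta_0$ small, let
\[
\kappa(t)=\int_0^\infty\frac{e^{it(\sqrt{1+\zeta}-1)}\,\chi(\zeta/\zeta_0)}{\zeta\,((\log\zeta+d)^2+\pi^2)}\,d\zeta .
\]
Splitting the integral at $\zeta=1/t$ and integrating by parts gives
\begin{equation}\label{eq:kappa}
\kappa=\frac1{\log t}+O\Big(\frac1{\log^2t}\Big),\qquad|\kappa'|\lesssim\frac1{t\log^2t},\qquad|\kappa''|\lesssim\frac1{t^2}.
\end{equation}

\begin{proposition}\label{prop:lin}
There is $c_*>0$ such that for $f=\Od(1)$ and $t\ge0$,
\[
e^{t\bJ}P_cf=c_*\,\bu^{(1)}\big(0,\ e^{it}\kappa(t)\ell_+(f),\ e^{it}\kappa(t)\ell_-(f)\big)+\sum_\pm e^{\pm it}\cK_\pm(t)f ,
\]
where $\partial_t^j\cK_\pm(t)f=\Ol(t^{-1-j+\sigma})$ for $j=0,1$. For $\omega\in\Omega$, the function $e^{t\bJ}(i\omega+0-\bJ)^{-1}P_cf$ has an expansion of the same form, with bounded multiples of $\ell_\pm(f)$ in place of $\ell_\pm(f)$.
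\end{proposition}

\begin{proof}
For $\zeta>0$ the two factorizations give
\begin{equation}\label{eq:dens}
\delta(\bM-1-\zeta)=\frac1{1+\zeta}\,\cB^*\operatorname{diag}\big(-\zeta^{-1}\uD_-\delta(H_2-\zeta)\uD_+,\ \delta(H_3-\zeta)\big)\cB .
\end{equation}
By Lemma~\ref{lem:thr}, near $\zeta=0$ this equals $c_*\,W\otimes\overline W/(\zeta((\log\zeta+d)^2+\pi^2))$ plus a symbol of size $\zeta^{-\sigma}$. With $\mu=\sqrt{1+\zeta}$,
\[
e^{t\bJ}P_c=\frac12\sum_\pm\int_0^\infty e^{\pm it\mu}\begin{pmatrix}1&\mp i/\mu\\ \pm i\mu&1\end{pmatrix}\delta(\bM-1-\zeta)\,d\zeta .
\]
The singular term, with $\mu=1$ in the matrix, gives the first term of the expansion. For the rest of the region $\zeta\lesssim\zeta_0$ we split at $\zeta=1/t$ and integrate by parts once or twice. The region $\zeta\gtrsim\zeta_0$ contributes $\Ol(t^{-3})$, by the limiting absorption principle and integration by parts. There, powers of $\bM$ falling on $f$ ensure convergence. Spatial derivatives are recovered by elliptic regularity.

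The factor $(i\omega+0\mp i\mu)^{-1}$ is smooth near $\mu=1$. Away from $\mu=1$, write it as $\int_0^\infty e^{-i(\omega\mp\mu)s}ds$. This turns the bound $t^{-3}$ into $\int_0^\infty(t+s)^{-3}ds\lesssim t^{-2}$.
\end{proof}

\subsection{The free evolution}
In the next lemma $S(\tau)$ may be any operator $e^{\pm i\tau\langle D\rangle}m(D)$ with $m$ a classical symbol. A fixed number of derivatives is lost.

\begin{lemma}\label{lem:free}
\begin{itemize}
\item[(a)] For $2\le p\le\infty$, $\|S(\tau)f\|_p\lesssim\tau^{-1+2/p}\|f\|_{p'}$.
\item[(b)] $\|S(\tau)f\|_{L^2(0,T;L^\infty)}\lesssim\sqrt{\log T}\,\|f\|_2$, and the dual estimate holds.
\item[(c)] $\tau\nabla S(\tau)=xS_1(\tau)+S_2(\tau)x+S_3(\tau)$, with operators $S_j$ of the same type. If $f=\Od(1)$, then $\nabla^jS(\tau)f=\Ol(\tau^{-1-\lceil j/2\rceil})$ for $j\le3$.
\item[(d)] If $|\nabla^jf|\lesssim\jx^{-1-j}$ for all $j$, then
\begin{gather*}
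\|S(\tau)f\|_\infty\lesssim\tau^{-\frac12},\qquad\|\nabla S(\tau)f\|_\infty\lesssim\tau^{-1}\log\tau,\qquad\nabla^2S(\tau)f=\Ol(\tau^{-\frac32}),\\
\sup_h\|\langle x-h\rangle^{-1}S(\tau)f\|_2\lesssim\tau^{-\frac12}\sqrt{\log\tau}.
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the standard dispersive estimate, and (b) follows from it by $TT^*$. The identity in (c) comes from commuting $x$ with $e^{\pm i\tau\langle D\rangle}$. Iterating it and using (a) gives the bounds.

For (d), split $f$ into pieces $f_R$ supported where $\jx\sim R$. By (a) and the $L^1$ bound for the Fourier transform,
\[
\|Sf_R\|_\infty\lesssim\min(R/\tau,1/R),\qquad\|\nabla Sf_R\|_\infty\lesssim\min(1/\tau,R^{-2}),\qquad\|Sf_R\|_2\lesssim1 .
\]
Summing over dyadic $R$ gives the first two bounds. The third follows by applying (c) to $\nabla f$. For the last, use the $L^\infty$ bound where $|x-h|\le\tau R$ and the $L^2$ bound elsewhere.
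\end{proof}

The propagator of $\partial_t-v\cdot\nabla-\bJ_0$ is $S(t,s)f=(S(t-s)f)(\cdot+\xi(t)-\xi(s))$. The translation does not affect $L^p$ norms.

\section{Bounds for the Radiation}\label{sec:rad}

We call $\br$ \emph{nonresonant} if for each $\omega\in\Omega$ there is a time-independent $\br_\omega=\Ol(1)$ such that
\[
\int_0^te^{-i\omega s}\br(s)\,ds=\br_\omega+\Ol(t^{-\frac12+O(\delta)}).
\]
Functions that are $O_2(t^{-3/2+O(\delta)})$ in the local norm are nonresonant. So are the functions $e^{\pm it}\cK_\pm(t)f$, by integration by parts. By Fubini's theorem and the same integration by parts, convolution with $e^{\pm it}\cK_\pm$ maps nonresonant functions, with bounds in $\Od$, to nonresonant functions.

\begin{proposition}\label{prop:rad}
Assume \eqref{eq:B1} and \eqref{eq:B2}. Let $\sigma\le\nu\lesssim\delta$, and suppose that
\begin{equation}\label{eq:H}
\bu^*\lesssim t^{-\frac12+\nu}\jx^{-1}+t^{-1+O(\delta)},\qquad\|\bu^*\|_3^3+t\|\bu^*\|^3_{L^6(|x|\ge t^{1/3})}\lesssim t^{-1+\nu}.
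\end{equation}
There are amplitudes $z(t)$, independent of $\nu$, with the following properties.
\begin{itemize}
\item[(a)] $|z|\lesssim t^{-\frac12+O(\nu)}$, $z_0=\ell_0(\bu)+O(t^{-1+O(\nu)})$, and $\dot z_j-i\omega_jz_j=O_2(t^{-\frac32+O(\delta)})$.
\item[(b)] $\bu=\bu^{(1)}(z)+\bu^{(2)}(z)+\br$, where $\br=\Ol(t^{-1+O(\nu)})$ is nonresonant.
\item[(c)] $\|\bu-\bu^{(1)}(z)\|_\infty\lesssim t^{-1+O(\nu)}$, and the second bound in \eqref{eq:H} holds with $\nu=0$.
\item[(d)] $|b(t)-b(s)|\lesssim s^{-1+O(\nu)}$ for $s\le t$.
\item[(e)] If $T_*=\infty$, the scattering statement in Theorem~\ref{thm:main}\,\textup{(i)} holds with the rate $t^{-\frac12+O(\delta)}$.
\end{itemize}
\end{proposition}

By \eqref{eq:crude}, the hypothesis \eqref{eq:H} holds with some $\nu=O(\delta)$.

\begin{proof}
\emph{Step 1: the incoming wave.} By \eqref{eq:f}, the function $\bh=\Lambda P_c\bbf$ solves
\[
(\partial_t-v\cdot\nabla-\bJ_0)\bh=\bF+\bC,\qquad\bC=\Lambda(\cC(\bu)+\cR),\qquad\bF=\cV P_c\bbf+\Od(t^{-1+O(\nu)}).
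\]
Let $\bg=\bh-\int_0^tS(t-s)\bF\,ds$. Then $\bg=\bg_1+\bg_2$, where
\[
\bg_1=S(t,0)\bh(0)+\int_0^tS(t,s)\bC\,ds,\qquad\bg_2=\int_0^t\big(S(t,s)-S(t-s)\big)\bF\,ds .
\]
We claim that, in the local norm,
\begin{equation}\label{eq:g}
\bg_1=\Ol(t^{-1+O(\nu)}),\qquad\nabla\bg_1=O_2(t^{-\frac32+O(\nu)}),\qquad\bg_2=\Ol(t^{-\frac32+O(\delta)}).
\end{equation}
The first bound follows from Lemma~\ref{lem:free}(a), since $\|\bC\|_1\lesssim t^{-1+\nu}$. For the third, Lemma~\ref{lem:free}(c) and \eqref{eq:v} bound the integrand by $t^{-1+O(\delta)}(t-s)^{-1}s^{-1/2+\nu}$.

For the second, split $\bC=\bC_{\rm in}+\bC_{\rm out}$ smoothly where $|x|\sim t^{1/3}$. By \eqref{eq:H} and \eqref{eq:crude},
\[
\|\jx\bC_{\rm in}\|_1\lesssim t^{-\frac32+O(\nu)},\qquad\|\bC_{\rm out}\|_2\lesssim t^{-2+\nu},\qquad\|\jx^{1-\sigma}\bC_{\rm out}\|_2\lesssim t^{-1+\nu}.
\]
We have $|\xi(t)-\xi(s)|\lesssim(t-s)^\delta$. So by Lemma~\ref{lem:free}(a),(c), the contribution of $\bC_{\rm in}$ to $\nabla\bg_1$ is locally at most
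\[
\int_0^t(t-s)^{-2+\delta}s^{-\frac32+O(\nu)}ds\lesssim t^{-\frac32+O(\nu)}.
\]
Now let $t\in[T,2T]$. For $s\ge T/2$, Lemma~\ref{lem:free}(b) bounds the $L^2_tL^\infty_x$ norm of the contribution of $\bC_{\rm out}$ by $T^{-1+O(\nu)}$. For $s\le T/2$, split $\bC_{\rm out}(s)$ at $|x|\sim T$. We apply (b) directly to the outer part, whose $L^2$ norm is at most $T^{-1+\sigma}s^{-1+\nu}$. To the inner part we apply the identity in (c). The terms with $S_2$ and $S_3$ contribute $T^{-1+O(\nu)}$ in $L^2_t$, by (b). The term with $xS_1$ is $\Ol(T^{-2+O(\delta)})$, by (a). The datum $\bh(0)$ is treated in the same way. This proves \eqref{eq:g}.

Since $(\partial_t-\bJ_0)\bg=v\cdot\nabla\bh+\bC$, it follows that $\partial_t\bg-\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\bg=O_2(t^{-3/2+O(\delta)})$ locally. As $\pm1\notin\Omega$, the function $\bg$ is nonresonant.

\smallskip
\emph{Step 2: expansion to first order.} The function $\bbf'=P_c\bbf-\Lambda^*\bg$ has compactly supported initial data. It solves an equation with a localized source:
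\begin{equation}\label{eq:fp}
(\partial_t-\bJ)\bbf'=P_c\cQ(\bu)+\cV'\bg+\cL'(v,\bu)+\Od(t^{-\frac32+O(\nu)}).
\end{equation}
Here $\cL'$ has the same properties as $\cL$. The right side is $\Od(t^{-1+O(\nu)})$. Put $\tilde z_0=\ell_0(\bbf)$, $A_\pm(t)=e^{-it}\ell_\pm(\bbf'(t))$, and
\begin{equation}\label{eq:zt}
\tilde z_\pm(t)=c_*e^{it}\Big(\kappa(t)A_\pm(0)+\int_0^t\kappa(t-s)\dot A_\pm(s)\,ds\Big).
\end{equation}
We have $P_c\bbf=P_c\bbf'+P_c\Lambda^*\bg$. The components of $\bbf$ along $\Theta$ and $iY$ are $O(t^{-1+O(\nu)})$, by the orthogonality conditions and Gauss' law. Thus Duhamel's formula, Proposition~\ref{prop:lin} and \eqref{eq:kappa} give
\begin{equation}\label{eq:first}
\bu=\bu^{(1)}(\tilde z)+\Ol(t^{-1+O(\nu)}),\qquad\dot{\tilde z}_j-i\omega_j\tilde z_j=O(t^{-1+O(\nu)}).
\end{equation}
With \eqref{eq:H}, this gives $|\tilde z|\lesssim t^{-1/2+O(\nu)}$. It also shows that the odd parts of $\bu$ and $\bF$ are $O(t^{-1+O(\nu)})$ locally.

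\smallskip
\emph{Step 3: expansion to second order.} By \eqref{eq:first}, $\cQ(\bu)=\sum\tilde z^\alpha\cQ_\alpha+\Od(t^{-3/2+O(\nu)})$. Put $\mathbf Y_\alpha=(i\omega_\alpha+0-\bJ)^{-1}P_c\cQ_\alpha$. Integration by parts gives
\begin{align*}
\int_0^te^{(t-s)\bJ}\tilde z^\alpha P_c\cQ_\alpha\,ds={}&\tilde z^\alpha(t)\mathbf Y_\alpha-\tilde z^\alpha(0)e^{t\bJ}\mathbf Y_\alpha\\
&-\int_0^te^{(t-s)\bJ}\mathbf Y_\alpha\,(\partial_s-i\omega_\alpha)\tilde z^\alpha\,ds,
\end{align*}
and $(\partial_s-i\omega_\alpha)\tilde z^\alpha=O(s^{-3/2+O(\nu)})$. We expand every propagator in Duhamel's formula for $P_c\bbf'$ by Proposition~\ref{prop:lin}. The terms containing $\kappa$ define $z_\pm$. The terms containing $\cK_\pm$ are $\Ol(t^{-1+O(\nu)})$ and nonresonant, and so is $P_c\Lambda^*\bg$.

For the component of $\bbf$ in $\C Y\times\C Y$, we subtract the corresponding component of $\sum\tilde z^\alpha(i\omega_\alpha+0-\bJ)^{-1}\cQ_\alpha$. By \eqref{eq:f}, the difference $d$ satisfies $(\partial_t-\bJ)d=O(t^{-3/2+O(\delta)})$. We put $z_0=\ell_0(d)$. The part of $d$ along $iY$ is $O(t^{-1+O(\nu)})$, and it is nonresonant because $\pm\lambda\notin\Omega$.

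Comparing with \eqref{eq:first} gives $z-\tilde z=O(t^{-1+O(\nu)})$. So we may replace $\tilde z^\alpha$ by $z^\alpha$, at the cost of $O(t^{-3/2+O(\nu)})$. Since $\bu=P\bbf+P\cT(\bu,\bu)$, formula \eqref{eq:u2} gives (b). We have also proved (a), except for the bound on $\dot z_\pm$.

\smallskip
\emph{Step 4: the resonant amplitudes vary slowly.} By Step 3, $y=e^{-it}z_\pm$ has the form $y=c\kappa+\kappa*\mathsf n$, where $|c|\lesssim1$ and
\[
\mathsf n=c_*e^{-it}\ell_\pm\big(\cV'\bg+\cL'(v,\bu)\big)+O(t^{-\frac32+O(\nu)}).
\]
We claim that $\mathsf n=O_2(t^{-3/2+O(\nu)})$. The functionals $\ell_\pm$ vanish on odd functions, so $\cL'$ contributes $O(t^{-2+O(\delta)})$. For a constant vector $\mathbf c$, the function $\cV'\mathbf c$ lies in the angular sectors of $Y$ and $\Theta$. Hence $\ell_\pm(\cV'\bg)$ depends only on $\nabla\bg$, and \eqref{eq:g} handles $\bg_1$.

It remains to treat $\bg_2$. By Lemma~\ref{lem:free}(c) and \eqref{eq:v}, the odd part of $\bF$ contributes at most $t^{-1+O(\delta)}\int_0^t(t-s)^{-1}s^{-1}ds$. For the even part, the integrand is an even function of $\xi(t)-\xi(s)$ that vanishes at zero. So it is bounded by $|\xi(t)-\xi(s)|^2(t-s)^{-3}s^{-1/2}t^{O(\delta)}$. Both contributions are $O(t^{-2+O(\delta)})$, and the claim follows.

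Let $c(t)=c+\int_0^{t/2}\mathsf n$. By \eqref{eq:kappa}, $y=\kappa(t)c(t)+O(t^{-1/2+O(\nu)})$. As $|y|\lesssim t^{-1/2+O(\nu)}$ and $|\kappa(t)|\gtrsim1/\log t$ for large $t$, we get $|c(t)|\lesssim t^{-1/2+O(\nu)}$. Now
\[
\dot y=\kappa'(t)c(t)+\int_0^{t/2}\big(\kappa'(t-s)-\kappa'(t)\big)\mathsf n\,ds+\int_{t/2}^t\kappa'(t-s)\mathsf n\,ds+\kappa(0)\mathsf n(t),
\]
and therefore
\begin{equation}\label{eq:ydot}
\dot z_\pm-iz_\pm=O_2(t^{-\frac32+O(\nu)}).
\end{equation}

\smallskip
\emph{Step 5: global bounds.} Let $\chi_t=\chi(x/\sqrt t)$ and $\bV=\bh-\chi_t\Lambda\bu^{(1)}(0,z_+,z_-)$. The term of $\bF$ that is linear in $z_\pm$ cancels, and
\begin{equation}\label{eq:V}
\begin{aligned}
(\partial_t-v\cdot\nabla-\bJ_0)\bV={}&\bC+\Od(t^{-1+O(\nu)})-\chi_t\Lambda\bu^{(1)}(0,\dot z_+-iz_+,\dot z_--iz_-)\\
&+O\big(|z|\,t^{-\frac32}\mathbf 1_{|x|\sim\sqrt t}+|z||v|\jx^{-2}\mathbf 1_{|x|\lesssim\sqrt t}\big).
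\end{aligned}
\end{equation}
On a dyadic time block $s\sim T'$, the right side is $O(T'^{\,O(\nu)})$ in $L^1_{s,x}$. We claim that the contribution $\bV_{T'}$ of this block to $\bV(t)$ satisfies
\begin{equation}\label{eq:block}
\|\bV_{T'}\|_2\lesssim T'^{\,-\frac12+O(\delta)},\qquad\|\bV_{T'}\|_\infty\lesssim t^{-1}T'^{\,O(\nu)} .
\end{equation}
For the first bound, use the dual of Lemma~\ref{lem:free}(b) on the $\Od$ term and the $L^1_sL^2_x$ norm on the others. The second follows from Lemma~\ref{lem:free}(a), except for the third term of \eqref{eq:V} when $T'\sim t$. There, Lemma~\ref{lem:free}(d) and \eqref{eq:ydot} give
\[
\int_{s\sim t}(t-s)^{-\frac12}|\dot z_\pm-iz_\pm|\,ds\lesssim t^{-1+O(\nu)} .
\]

Interpolating in \eqref{eq:block} gives $\|\bV_{T'}\|_p\lesssim t^{-1+2/p}T'^{\,-1/p+O(\delta)}$, which is summable in $T'$ for $p=3,6$. The initial datum is handled by Lemma~\ref{lem:free}(a). Hence
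\[
\|\bV\|_3\lesssim t^{-\frac13},\qquad\|\bV\|_6\lesssim t^{-\frac23},\qquad\|\bV\|_\infty\lesssim t^{-1+O(\nu)} .
\]
Moreover,
\begin{equation}\label{eq:uV}
\bu=\Lambda^*\bV+\chi_t\bu^{(1)}(z)+O\big((\bu^*)^2\big)+\Od(t^{-1+O(\nu)}).
\end{equation}
The $L^6(|x|\ge t^{1/3})$ norm of $\bu^{(1)}(z)$ is $O(t^{-13/18+O(\delta)})$, and $13/18>2/3$. This proves (c). Summing the first bound in \eqref{eq:block} over $T'\gtrsim t$ gives (e).

\smallskip
\emph{Step 6: the momentum.} By \eqref{eq:uV} and the bounds just proved,
\[
\langle p,\uD_ju\rangle=\langle\bV_2,\partial_j\bV_1\rangle+O(t^{-1+O(\nu)}),
\]
where $\bV=(\bV_1,\bV_2)$. The first term on the right is conserved by $S(t,s)$. By \eqref{eq:V}, its variation on a block $t\sim T'$ is at most $T'^{\,O(\nu)}\sup\|\nabla\bV\|_\infty\lesssim T'^{\,-1+O(\nu)}$. Now (d) follows from \eqref{eq:mom}.
\end{proof}

\section{The Amplitudes I: The System of ODEs and the Fermi Golden Rule}\label{sec:fgr}

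Consider the cubic polynomial
\[
\ell_j\big(2\cQ(\bu^{(1)},\bu^{(2)})+\cC(\bu^{(1)})\big),
\]
and keep its monomials of frequency $\omega_j$. Rotations fix $z_0$ and multiply $z_\pm$ by $e^{\mp2i\vartheta}$. Since $0<\lambda<1$, a quartic monomial that is invariant under rotations and has frequency zero is a function of $|z_0|,|z_+|,|z_-|$. The retained part therefore has the form $\cc_j(z)z_j$, where $\cc_j$ is linear in $|z_0|^2,|z_+|^2,|z_-|^2$.

\begin{proposition}\label{prop:fgr}
We have $2\Re\cc_j=-\sum_k\Gamma_{jk}|z_k|^2$, where
\[
\Gamma_{jk}\ge0,\qquad\Gamma_{+-}=\Gamma_{-+},\qquad\Gamma_{00}>0,\qquad\Gamma_{++}=\Gamma_{--}>0 .
\]
\end{proposition}

\subsection{Dissipative structure}
Since $(\sd-\bJ)\bu^{(2)}=\bN_2(\bu^{(1)})$,
\[
2\cQ(\bu^{(1)},\bu^{(2)})+\cC(\bu^{(1)})=2P\bN_2(\bu^{(1)},\bu^{(2)})+P\bN_3(\bu^{(1)})-2(\sd-\bJ)\cT(\bu^{(1)},\bu^{(2)}).
\]
All pairings with $W$ converge absolutely, and the last term does not contribute at frequency $\omega_j$.

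Let $\varphi$ be the first component of $u^{(1)}$, and put $\varrho=\Im(\bar\varphi\,\sd\varphi)$ and $\eta_0=(-\Delta+U^2)^{-1}\varrho$. In second-order form, the quadratic source is $\Sigma_2=\cN_2(u^{(1)})+\cG\,\sd\eta_0$. Modulo the range of $\cG$, the cubic source is
\[
\Sigma_3=\cN_3(u^{(1)})+2\cN_2(u^{(1)},u^{(2)})+\big(\sd(i\eta_0\varphi)+i\eta_0\,\sd\varphi,\ 0\big).
\]
Let $\mathbb E$ denote the average over the three phases. We have $\cG^*\sd_ju^{(1)}=0$, so the definition of $\ell_j$ gives
\[
|z_j|^2\Re\cc_j=k_j\,\mathbb E\langle\Sigma_3,\sd_ju^{(1)}\rangle,\qquad k_0=\tfrac1{4\lambda},\quad k_\pm=\tfrac12 .
\]

Since $\cN_3$ is a gradient, its term is the average of a $\sd_j$-derivative and vanishes. After integrating $\sd$ by parts, the last term of $\Sigma_3$ gives
\[
-\mathbb E\int\eta_0\,\sd_j\varrho=-\tfrac12\,\mathbb E\,\sd_j\int\varrho\,(-\Delta+U^2)^{-1}\varrho=0 .
\]
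Since $\cN_2$ is a gradient, the middle term gives $\mathbb E\langle\sd_j\cN_2(u^{(1)}),u^{(2)}\rangle$.

Gauge invariance of the static energy gives $\cG^*\cN_2(u^{(1)})=-\sd\varrho$. Hence $\cG^*\Sigma_2=0$, and so $\cG^*u^{(2)}=0$. We may therefore replace $\cN_2(u^{(1)})$ by $\Sigma_2=\sum z^\alpha\Sigma_\alpha$ in the last average. The coefficient of $z^\alpha$ in $u^{(2)}$ is $(\bM-\omega_\alpha^2+i0\,\omega_\alpha)^{-1}\Sigma_\alpha$. Writing $\sd_jz^\alpha=in_j(\alpha)z^\alpha$, we obtain
\[
|z_j|^2\Re\cc_j=-\pi k_j\sum_{|\omega_\alpha|>1}n_j(\alpha)\operatorname{sgn}(\omega_\alpha)\,|z^\alpha|^2\,\big\langle\delta(\bM-\omega_\alpha^2)\Sigma_\alpha,\Sigma_\alpha\big\rangle .
\]
The monomials with $|\omega_\alpha|>1$ are the products $z_kz_l$ and their conjugates. For these, $n_j\operatorname{sgn}\omega_\alpha\ge0$. This proves $\Gamma_{jk}\ge0$ and $\Gamma_{+-}=\Gamma_{-+}$. The coefficient of $z_0^2$ in $\Sigma_2$ is $\cN_2(Y)$, so $\Gamma_{00}>0$ by (S2).

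\subsection{The Fermi Golden Rule for the resonance}
We have $\cB W=(w,0)$ and $\uD_-\bar\Phi=0$. By \eqref{eq:N}, the coefficients of $z_+^2$ and of $\bar z_-^2$ in $\Sigma_2$ are both
\[
\tfrac12\cB^*\big(\uD_-(\bar\Phi w^2),\,0\big),
\]
and those of $\bar z_+^2$ and $z_-^2$ vanish. So $\Gamma_{++}=\Gamma_{--}$. By \eqref{eq:dens}, this number is a positive multiple of $\langle\delta(H_2-3)\bar\Phi w^2,\bar\Phi w^2\rangle$. Since $\bar\Phi w^2=U^3r^{-2}e^{-i\theta}$, the following lemma completes the proof of Proposition~\ref{prop:fgr}.

\begin{lemma}
Let $f$ be the solution of
\[
-f''-\frac{f'}r+\frac{(1+a_\theta)^2}{r^2}f+\uB f=3f
\]
that is regular and positive near $0$. Then $I=\int_0^\infty U^3f\,dr/r>0$.
\end{lemma}

\begin{proof}
Put $h=Uf/r^2$ and $\mathsf w=r^5/U^2$. The vortex equations give
\[
(\mathsf wh')'=-3\mathsf wh,\qquad\mathsf w\,\big((U/r)^4\big)'=-4a_\theta U^2 .
\]
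Two integrations by parts yield
\[
I=\int_0^\infty(U/r)^4h\,\mathsf w\,dr=\frac43\int_0^\infty h\,d(a_\theta U^2),
\]
and $d(a_\theta U^2)$ is a probability measure.

\emph{Bounds for the vortex.} We have $\Delta\log U^2=U^2-1$ for $r>0$. We claim that
\begin{equation}\label{eq:U}
1-(1+r^2/6)^{-2}\le U^2\le\tanh^2y,\qquad y=\sqrt{3/8}\;r .
\end{equation}
The left side $m$ satisfies
\[
\Delta\log m=48(12+r^2)^{-2}-48(6+r^2)^{-2}\ge m-1 .
\]
For the right side, the opposite inequality reduces to $\cosh s+2\ge3s^{-1}\sinh s$ with $s=2y$, which holds term by term. In both cases $\log(m/U^2)$ is smooth on $\R^2$ and tends to zero at infinity. So the maximum principle gives \eqref{eq:U}.

Integrating $a_\theta'=r\uB$ gives
\[
\tfrac43(y\tanh y-\log\cosh y)\le a_\theta\le\frac{r^2}{4(1+r^2/6)},\qquad r^2\uB\le\tfrac34 .
\]
We obtain the following lower bounds.
\[
\begin{array}{c|ccc}
r&1.4&1.75&2.2\\\hline
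U^2&0.431&0.561&0.693\\
a_\theta&0.354&0.476&0.609\\
a_\theta U^2&0.15&0.26&0.42
\end{array}
\]

\emph{Bounds for $h$.} The function $g=\sqrt r\,f=r^{5/2}h/U$ solves $g''+(3-V)g=0$, where
\[
V=\big((1+a_\theta)^2-\tfrac14\big)r^{-2}+\uB .
\]
The bounds above show that $V$ is decreasing and that $\frac3{4r^2}\le V\le\frac3{4r^2}+1$. We compare $g$ with $\sqrt rJ_1(\sqrt3r)$ and $\sqrt rJ_1(\sqrt2r)$ by Sturm's theorem. The first positive zero of $J_1$ exceeds $3.83$, and the first critical point of $\sqrt xJ_1(x)$ lies in $(2.16,2.17)$. Hence $g>0$ on $(0,2.2]$, and the first critical point $r_*$ of $g$ lies in $[1.24,1.54]$.

Normalize $g(r_*)=1$. Since $g''\ge-3g$ where $g>0$, we have $g(r)\ge\cos\sqrt3(r-r_*)$ for $|r-r_*|\le\pi/(2\sqrt3)$. With \eqref{eq:U}, this gives $h(1.4)\ge0.27$ and $h(1.75)\ge0.11$. Also, $h$ decreases as long as it is positive.

For $r\ge r_*$ the quantity $g^2+g'^2/(3-V)$ is nonincreasing, so $|g|\le1$ and $|g'|\le\sqrt3$. Thus, for $r\ge2.2$,
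\[
h\ge-r^{-5/2}\min\big(1,\sqrt3(r-2.2)\big)\ge-0.08 .
\]
Altogether,
\[
h\ge-0.08+0.08\cdot\mathbf 1_{[0,2.2]}+0.11\cdot\mathbf 1_{[0,1.75]}+0.16\cdot\mathbf 1_{[0,1.4]} .
\]
Therefore $\frac34I\ge-0.08+0.08\cdot0.42+0.11\cdot0.26+0.16\cdot0.15>0$.
\end{proof}

\section{The Amplitudes II: Estimates}\label{sec:ode}

In this section we assume \eqref{eq:B1} and \eqref{eq:B2}, and we use Proposition~\ref{prop:rad} with $\nu=O(\delta)$.

\subsection{The effective equations}
\begin{lemma}\label{lem:ode}
There are functions $Z_j$ on $[0,T_*]$ such that
\[
\dot Z_j=\cc_j(z)\,e^{-i\omega_jt}z_j,\qquad Z_j=e^{-i\omega_jt}\ell_j(\bbf)+O(t^{-1+O(\delta)}).
\]
In particular, $e^{-i\lambda t}z_0=Z_0+O(t^{-1+O(\delta)})$.
\end{lemma}

\begin{proof}
Apply $\ell_j$ to \eqref{eq:f}. In $\cC(\bu)$, $\cL(v,\bu)$ and $v\cdot\uD\bbf$ we may replace $\bu$ and $\bbf$ by $\bu^{(1)}(z)$, and we may drop $\cR$. The error is $O(t^{-2+O(\delta)})$. To see this, use Proposition~\ref{prop:rad}(c) for $|x|\le t$ and \eqref{eq:crude} for $|x|\ge t$, together with $|\nabla^jW|\lesssim\jx^{-1-j}$ and an integration by parts in the drift term. The two terms containing $v$ are then odd, so they drop out. By Proposition~\ref{prop:rad}(b),
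\[
(\partial_t-i\omega_j)\ell_j(\bbf)=\ell_j\big(\cQ(\bu^{(1)})+2\cQ(\bu^{(1)},\br)+2\cQ(\bu^{(1)},\bu^{(2)})+\cC(\bu^{(1)})\big)+O(t^{-2+O(\delta)}).
\]

Multiply by $e^{-i\omega_jt}$ and integrate over a subinterval of $[T,2T]$. By Proposition~\ref{prop:rad}(a), the supremum and the total variation of $e^{-i\omega_kt}z_k$ there are $O(T^{-1/2+O(\delta)})$. Integration by parts therefore bounds by $O(T^{-1+O(\delta)})$ the contribution of every quadratic or cubic monomial of frequency other than $\omega_j$. The same bound holds for the term containing $\br$, because $\br$ is nonresonant and $\pm(\omega_j\pm\omega_k)\in\Omega$.

Define $Z_j$ by its differential equation and by $Z_j(T_*)=e^{-i\omega_jT_*}\ell_j(\bbf(T_*))$. Summing over dyadic intervals between $t$ and $T_*$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:rel}
Suppose that $|z|^2\le M\log t/t$ on $[0,T']$, where $T'\le T_*$. Then for $T_0(M)\le t\le T'$,
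\begin{equation}\label{eq:rel}
e^{-it}z_\pm=\frac{c_*Z_\pm}{\log t}+O(t^{-\frac12}),
\end{equation}
with an implicit constant independent of $M$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:gW}
|\ell_\pm(\Lambda^*\bg)|\lesssim t^{-\frac12}\log t .
\end{equation}
Move the propagators onto $\Lambda W$ and use Lemma~\ref{lem:free}(d). The datum contributes $t^{-1/2}\sqrt{\log t}$, since $\jx\bh(0)\in L^2$. By the lossless bound in Proposition~\ref{prop:rad}(c), $\|\bC\|_1\lesssim1/t$. So $\bC$ contributes
\[
\int_0^t(t-s)^{-\frac12}s^{-1}ds\lesssim t^{-\frac12}\log t .
\]
For $\bg_2$ we use parity as in Step 4 of the proof of Proposition~\ref{prop:rad}. The odd and even parts of $\bF$ contribute at most $t^{O(\delta)}$ times
\[
\int_0^t\frac{t-s}t\,(t-s)^{-1}s^{-1}ds\qquad\text{and}\qquad\int_0^t\frac{(t-s)^2}{t^2}\,(t-s)^{-\frac32}s^{-\frac12}ds,
\]
respectively. Both are $O(t^{-1+O(\delta)})$, and \eqref{eq:gW} follows.

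Consequently the function $A_\pm$ in \eqref{eq:zt} satisfies $A_\pm=Z_\pm+O(t^{-1/2}\log t)$. Also $|\dot A_\pm|\lesssim t^{-1+O(\delta)}$, by \eqref{eq:fp}. We rewrite \eqref{eq:zt} as
\[
c_*^{-1}e^{-it}\tilde z_\pm=\kappa(t)A_\pm(t)+\int_0^t\kappa'(\tau)\big(A_\pm(t-\tau)-A_\pm(t)\big)\,d\tau .
\]
The range $\tau\le t^{1/4}$ contributes $O(t^{-3/4+O(\delta)})$. In the other terms we may replace $A_\pm$ by $Z_\pm$ at the cost of $O(t^{-1/2})$, by \eqref{eq:kappa}. Since $|\dot Z_\pm|\lesssim|z|^3$, the remaining integral is bounded by
\[
\frac C{\log^2t}\int_0^t|z(s)|^3\Big|\log\frac t{t-s}\Big|\,ds\lesssim\frac{M^{3/2}}{\sqrt{t\log t}} .
\]
(In this integral the ratio $t/(t-s)$ has its literal meaning.) Finally, replacing $\kappa$ by $1/\log t$ costs $O(\sqrt M/\sqrt{t\log t})$, and $z-\tilde z=O(t^{-1+O(\delta)})$.
\end{proof}

\subsection{Sharp upper bounds}
\begin{proposition}\label{prop:up}
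On $[0,T_*]$ we have $|z_0|^2\lesssim1/t$ and $|z_\pm|^2\lesssim\log t/t$. Moreover, \eqref{eq:rel} holds for $t\ge T_0$, where $T_0$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
Let $M$ be large, and assume that $|z|^2\le M\log t/t$ on $[0,T']$. For $t\ge T_0(M)$, Proposition~\ref{prop:fgr} and Lemmas~\ref{lem:ode} and~\ref{lem:rel} give
\[
\frac d{dt}|Z_0|\le-c|Z_0|^3+Ct^{-2+O(\delta)},\qquad
\frac d{dt}|Z_\pm|\le-c\,\frac{|Z_\pm|^3}{\log^3t}+CM\,t^{-\frac32}\log t .
\]
Let $M_0$ be large in terms of $c$ only, and increase $T_0(M)$ if necessary. Then $M_0t^{-1/2}$ and $M_0t^{-1/2}\log^{3/2}t$ are strict supersolutions of these two inequalities for $t\ge T_0$.

On $[0,T_0]$, the quantities $z$ and $\ell_j(\bbf)$ tend to zero with $\eps$, by Lemma~\ref{lem:high} and interpolation. So for small $\eps$, the functions $|Z_j|$ lie below the barriers at time $T_0$, and they remain there. By \eqref{eq:rel}, $|z|^2\le CM_0^2\log t/t$. For $M\gg M_0^2$ this improves the assumption, and continuity gives $T'=T_*$.
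\end{proof}

\subsection{The asymptotic law}
From now on suppose that $T_*=\infty$. Letting the final time in Lemma~\ref{lem:ode} tend to infinity, and using the barriers above, we may take $Z_j(\infty)=0$.

\begin{proposition}\label{prop:law}
The limit $L$ exists and belongs to $\{0,L_1,L_2\}$, where
\[
L_1=\frac1{c_*\Gamma_{++}},\qquad L_2=\frac2{c_*(\Gamma_{++}+\Gamma_{+-})} .
\]
If $L=0$, then $|z_\pm|\lesssim t^{-1/2}$.
\end{proposition}

\begin{proof}
Put $\rho_\pm=c_*^2\,t\,|Z_\pm|^2/\log^3t$. These functions are bounded. By \eqref{eq:rel}, $t|z_\pm|^2/\log t=\rho_\pm+o(1)$, and
\[
t\dot\rho_\pm=\rho_\pm\,\partial_{\rho_\pm}H+o(1),\qquad
H=\rho_++\rho_--\tfrac12c_*\Gamma_{++}(\rho_+^2+\rho_-^2)-c_*\Gamma_{+-}\rho_+\rho_- .
\]
So $t\dot H=\sum_\pm\rho_\pm(\partial_{\rho_\pm}H)^2+o(1)$. The sum vanishes only at equilibria of the limiting system, and there $2H=\rho_++\rho_-\in\{0,L_1,L_2\}$. For large $t$, $H$ can cross any other level only upward, so $H$ converges. Every limit of translates in the variable $\log t$ solves the limiting system with $H$ constant, and is therefore an equilibrium. Hence $\rho_++\rho_-$ converges to one of the three values.

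Now let $\beta=|(Z_+,Z_-)|\sqrt t/\log t$. We have $|\dot Z_\pm|\lesssim|z|^3\lesssim(1+\beta)^3t^{-3/2}$. So for $t\ge T_0$,
\[
t\dot\beta\ge\tfrac13\beta-C(1+\beta)^3/\log t .
\]
Thus $t\dot\beta\ge\beta/4$ whenever $1\le\beta\le c\sqrt{\log t}$ and $t$ is large. If $\beta(t_0)\ge1$ for one large $t_0$, then eventually $\beta\ge c\sqrt{\log t}$, and $L>0$. Otherwise \eqref{eq:rel} gives $|z_\pm|\lesssim t^{-1/2}$.
\end{proof}

The last lemma connects the effective equations to the initial data.

\begin{lemma}\label{lem:short}
If the solution is even, then $e^{-i\omega_jt}\ell_j(\bbf(t))=\ell_j(\bu(0))+O(\eps^{6/5})$ for $0\le t\le T_1=\eps^{-3/2}$.
\end{lemma}

\begin{proof}
By uniqueness of the decomposition, $\xi=v=b=0$, so $\bg_2=0$ and $|\cR|\lesssim(\bu^*)^4$. Let $\eps_1$ stand for $\eps^{1-O(\delta)}$. By \eqref{eq:crude}, $\|\bu^*\|_{L^2\cap L^\infty}\lesssim\eps_1$ on $[0,T_1]$. Lemma~\ref{lem:free}(b) gives
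\[
\|\bg\|_{L^2(0,T_1;L^\infty)}\lesssim\eps_1+\eps_1^3T_1\lesssim\eps_1 .
\]
The other terms on the right side of \eqref{eq:fp} have $L^2_t$ norm at most $\eps_1^2T_1^{1/2}\lesssim\eps_1$. The kernels $\cK_\pm$ and $\kappa'$ have $L^1(0,T_1)$ norm $O(T_1^\sigma)$. So both errors in \eqref{eq:first} are $O(\eps_1)$ in $L^2(0,T_1)$, and $|\tilde z|\lesssim\eps_1$.

Apply $e^{-i\omega_jt}\ell_j$ to \eqref{eq:f}, integrate in time, and integrate the monomials $\tilde z^\alpha$ by parts. The term $\cQ(\bu)$ contributes $O(\eps_1^2T_1^{1/2})$. The terms $\cC$ and $\cR$ contribute $O(\eps_1^3T_1)$. Finally, $\ell_j(\bbf-\bu)=O(\eps_1^2)$.
\end{proof}

\section{Conclusion of the Proof of Theorem~\ref{thm:main}}\label{sec:end}

\emph{Closing the bootstrap.} Suppose that \eqref{eq:B1} and \eqref{eq:B2} hold on $[0,T_*]$. By Proposition~\ref{prop:rad}(c) with $\nu=O(\delta)$ and by Proposition~\ref{prop:up}, the hypothesis \eqref{eq:H} holds with $\nu=\sigma$. A second application of Proposition~\ref{prop:rad} gives
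\begin{equation}\label{eq:final}
|\bu|+|\nabla u|\lesssim\sqrt{\frac{\log t}t}\,\jx^{-1}+t^{-1+O(\sigma)},\qquad|b(t)-b(s)|\lesssim s^{-1+O(\sigma)}\quad(s\le t).
\end{equation}
Since $\sigma=\delta^2$, the first bound improves \eqref{eq:B2} for $t\ge T_0$, where $T_0$ does not depend on $\eps$. On $[0,T_0]$, \eqref{eq:B2} is improved by \eqref{eq:crude} when $\eps$ is small. Thus \eqref{eq:B2} and \eqref{eq:final} hold for as long as \eqref{eq:B1} does.

\emph{Choice of the Lorentz frame.} Let $\mathrm v$ range over the disc $|\mathrm v|\le C_1\eps$, where $C_1$ is large, and write $b_{\mathrm v}$ for $b$ in the boosted frame. Suppose that \eqref{eq:B1} fails at some time for every $\mathrm v$. Call a time $s$ \emph{admissible} for $\mathrm v$ if
\[
|b_{\mathrm v}(s)|>s^{-1+\delta}\qquad\text{and}\qquad|b_{\mathrm v}(t)|<2t^{-1+\delta}\ \text{ on }[0,s].
\]
Each $\mathrm v$ has an admissible time, and for fixed $s$ admissibility is an open condition on $\mathrm v$. Admissible times are large, since $|b|\lesssim\eps$. By \eqref{eq:final}, two admissible times $s\le t$ for the same $\mathrm v$ satisfy $|b_{\mathrm v}(t)-b_{\mathrm v}(s)|\le\frac12|b_{\mathrm v}(s)|$.

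Take a finite partition of unity $\{\varsigma_i\}$ on the disc and times $s_i$ that are admissible on the support of $\varsigma_i$. Then $\sum_i\varsigma_i(\mathrm v)\,b_{\mathrm v}(s_i)$ is a continuous vector field without zeros. By \eqref{eq:mom} and Lemma~\ref{lem:boost}, $b_{\mathrm v}(t)=-\mathrm v+\mathcal P/\pi+O(\eps^2)$ for all $t$. So the field points inward on the boundary of the disc, which contradicts Brouwer's theorem. Hence there is a frame in which $T_*=\infty$. For an even solution $b\equiv0$, and the original frame will do.

\emph{Parts \textup{(i)} and \textup{(ii)}.} These follow from \eqref{eq:B1}, \eqref{eq:v} and Propositions~\ref{prop:rad}, \ref{prop:up} and~\ref{prop:law}, after renaming $\delta$. Replacing $z_0$ by $\ell_0(\bu)$ changes it by $O(t^{-1+O(\sigma)})$, and $|\ell_0(\bu)|\lesssim\eps$ by Lemma~\ref{lem:mod}.

\emph{Part \textup{(iii)}.} Suppose that $L=0$, so that $|z|\lesssim t^{-1/2}$. For $t\ge T_1$, part (i) gives
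\[
\eps\gtrsim\|\bu\|_{L^2(|x|\le t^{1/4})}\ge c\big(|z_0|+|z_\pm|\sqrt{\log t}\,\big)-Ct^{-\frac34+\delta}.
\]
Thus $|z_0|\lesssim\eps$ and $|z_\pm|\lesssim\eps\theta$, where $\theta=|\log\eps|^{-1/2}$. Since $Z_\pm(\infty)=0$,
\[
|Z_\pm(T_1)|\lesssim\int_{T_1}^\infty\min(\eps^2,t^{-1})\min(\eps\theta,t^{-\frac12})\,dt\lesssim\eps\theta|\log\theta| .
\]
By Lemmas~\ref{lem:ode} and~\ref{lem:short}, $Z_\pm(T_1)=\ell_\pm(\bu(0))+O(\eps^{6/5})$. For small $\eps$ this contradicts the hypothesis of (iii).

\emph{Part \textup{(iv)}.} All the objects constructed above are equivariant, and $\ell_\pm$ vanishes on equivariant functions. So $z_\pm\equiv0$. For $t\le T_1$ the asserted formula follows from Lemma~\ref{lem:short}, since $\eps^2T_1=\eps^{1/2}$. For $t\ge T_1$, Lemma~\ref{lem:ode} and Proposition~\ref{prop:fgr} give
\[
\frac d{dt}|Z_0|^{-2}=\Gamma_{00}\Big(1+O\big(t^{-1+O(\delta)}/|Z_0|\big)\Big),\qquad Z_0(T_1)=z_0(0)+O(\eps^{6/5}).
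\]
As long as $|Z_0|\gtrsim\min(\eps,t^{-1/2})$, the relative error in this equation is $O(\eps^{1/3})$. Integrating the equation recovers that lower bound, and it yields the formula with $\Gamma=\Gamma_{00}$. \qed

\end{document}
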